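\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\co}{\thinspace\colon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
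\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title{On Koll\'ar's rationality conjecture for homology projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a non-rational complex projective surface with quotient singularities, the Betti numbers of the projective plane and simply connected smooth locus. This disproves a conjecture of Koll\'ar. The surface is obtained from a Dolgachev surface by contracting a $(-3)$-curve and an $E_8$-configuration.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $S$ be a {\em rational homology projective plane}, that is, a normal complex projective surface with quotient singularities and the Betti numbers of $\CP^2$, and let $S^0$ be its smooth locus. In his work on Seifert bundles Koll\'ar conjectured that {\em if $S^0$ is simply connected then $S$ is rational}; see~\cite[4.17]{Ko05} and~\cite[Conjecture~29]{Ko08}. Keum~\cite{Ke07} proved this when the minimal resolution has at most three exceptional curves over each singular point, assuming only $H_1(S^0;\Z)=0$. The companion conjecture, that $S$ has at most three singular points if $S^0$ is simply connected, was recently proved by Jo, Park and Park~\cite{JPP26}. As far as we know, no non-rational example was known even with $H_1(S^0;\Z)=0$.

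The purpose of this paper is to show that the rationality conjecture is false. Our homology computation parallels the method used by Lisca and Parma~\cite{LP} to study rational balls in $\CP^2$. They glue a minimal resolution to a $4$-manifold with $b_2=1$, complete the exceptional classes to a basis of the resulting unimodular lattice by adding one vector, and extract obstructions from the values of a characteristic class. In our case the added vector is itself characteristic and of square zero. The lattice
\[
(-E_8)\oplus\begin{pmatrix}-3&1\\1&0\end{pmatrix}
\]
has this property, and it is the intersection lattice of an elliptic surface containing a certain configuration of nine rational curves. The lattice accounts for the homology of the example. Most of the paper is devoted to the two things it cannot provide: the existence of the curves, and the passage from $H_1$ to $\pi_1$.

\begin{thm}\label{t:main}
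There is a rational homology projective plane $S$ with the following properties:
\begin{itemize}
\item $S$ has exactly two singular points, of types $\frac13(1,1)$ and $E_8$;
\item $K_S$ is ample and $K_S^2=1/3$;
\item the minimal resolution of $S$ is a minimal elliptic surface of Kodaira dimension one, with two multiple fibers of multiplicities $2$ and $3$;
\item $S^0$ is simply connected.
\end{itemize}
In particular, $S$ is a counterexample to Koll\'ar's conjecture.
\end{thm}

\begin{rems}\label{r:earlier}
(a) The closest earlier example is Ishida's surface~\cite{Is88}, discussed in~\cite[Section~4]{Ke07}. It also has multiple fibers of multiplicities $2$ and $3$ and a $6$-section which is a $(-3)$-curve. Its other singular fibers are of type $I_3$, and the associated homology plane has $H_1(S^0;\Z)\cong\Z/3\Z$.
(b) Jo, Park and Park~\cite[Section~1]{JPP24} list eight singularity types of index three for which the existence of a realization with ample canonical class was unknown. Theorem~\ref{t:main} settles the type which they denote by $A_1(1)E_8$.
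\end{rems}

\begin{cor}\label{c:homeo}
There are two homeomorphic rational homology projective planes with simply connected smooth loci, only one of which is rational.
\end{cor}

\begin{proof}
By~\cite{JPP24} there is a log del Pezzo, hence rational, homology plane $S'$ with the same singularities as $S$ and simply connected smooth locus. Remove from $S$ and $S'$ conical neighborhoods of the singular points and a thickened arc joining them. We obtain two smooth, simply connected $4$-manifolds with intersection form $(3)$ and the same boundary, whose first homology group is $\Z/3\Z$. Both automorphisms of this group are induced by isometries of $(3)$. By~\cite{Bo86} the identification of the boundaries extends to a homeomorphism, which in turn extends over the removed pieces.
\end{proof}

\begin{rem}
We reduce the existence of the $(-3)$-curve to the degeneracy of an explicit $13\times12$ matrix, find a solution over $\F_7$ and lift it to characteristic zero. The computations can be checked by hand. To exclude a finite non-trivial fundamental group we apply Castelnuovo's inequality to the universal cover, a classical technique~\cite{Be79}. To exclude an infinite one we prove an $L^2$ substitute for that inequality. It is modelled on the inequalities of Pardini~\cite{Pa05} and Barja~\cite{Ba15} for abelian covers. Its proof borrows from the use of $L^2$ sections in~\cite{Ko95,NR98}, from Nori's weak Lefschetz theorem~\cite{No83} and from the study of random zero sets of Bergman spaces (cf.~\cite{LZ18}).
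\end{rem}

The $E_8$ singularity is not cyclic, so Theorem~\ref{t:main} leaves open the following special case of the conjecture.

\begin{question}
Is $S$ rational if $S^0$ is simply connected and all the singularities of $S$ are cyclic?
\end{question}

\section{A Dolgachev surface and its intersection lattice}\label{s:lattice}

The following proposition will be proved in Section~\ref{s:bundle}.

\begin{prop}\label{p:exist}
There is a relatively minimal projective elliptic surface $\pi\co X\to\CP^1$ whose singular fibers are of types $II^*$, $I_1$, $I_1$, ${}_2I_0$, ${}_3I_0$, with the following properties. The Jacobian of the generic fiber has no rational point of order two, and $X$ contains a smooth rational curve $C$ with $C^2=-3$ which is disjoint from the eight multiple components $\Theta_1,\ldots,\Theta_8$ of the fiber of type $II^*$.
\end{prop}

Any surface with these singular fibers has Euler number $12$, hence $\chi(\cO_X)=1$. If $\Phi$ is a general fiber, the canonical bundle formula~\cite[V.12]{BHPV} gives
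\begin{equation}\label{e:canonical}
K_X\equiv\Big(-1+\frac12+\frac23\Big)\Phi=\frac16\,\Phi.
\end{equation}
Thus $X$ is minimal of Kodaira dimension one, and the degree of every divisor on the generic fiber is a multiple of $6$. The curves $\Theta_i$ form an $E_8$-configuration. Let $S$ be obtained by contracting them and $C$. Its singular points are of types $E_8$ and $\frac13(1,1)$, and it is projective by~\cite{Ar62}.

\begin{lemma}\label{l:lattice}
The surface $S$ is a rational homology projective plane, $K_S$ is ample, $K_S^2=1/3$ and $H_1(S^0;\Z)=0$. Moreover, $\pi_1(S^0)$ is normally generated by a meridian of $C$.
\end{lemma}

\begin{proof}
Let $X^*=X\setminus\bigcup\Theta_i$. Every fiber of $X^*\to\CP^1$, apart from the two multiple ones, has a reduced component. Hence the cokernel of $\pi_1(\Phi)\to\pi_1(X^*)$ is the orbifold group $\langle\gamma_1,\gamma_2\mid\gamma_1^2,\gamma_2^3,\gamma_1\gamma_2\rangle$, which is trivial. So $\pi_1(X^*)$ is abelian. Since $\Phi$ can be deformed inside $X$ into the simply connected fiber of type $II^*$, we also get $\pi_1(X)=1$. Therefore $\La=H_2(X;\Z)$ is a unimodular lattice of rank $10$.

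By adjunction $K_X\cdot C=1$ and $K_X\cdot\Theta_i=0$, and by~\eqref{e:canonical} $K_X^2=0$. The Gram matrix of $\Theta_1,\ldots,\Theta_8,C,K_X$ is thus the one displayed in the introduction. It is unimodular, so these classes are a basis of $\La$. In particular, the sublattice $\La'$ spanned by the first nine is primitive, and the sequence of the pair $(X,S^0)$ gives
\[
H_1(S^0;\Z)\cong\operatorname{coker}\big(\La\to\operatorname{Hom}(\La',\Z)\big)=0.
\]
The abelian group $\pi_1(X^*)$ is a quotient of $H_1(S^0;\Z)$, hence trivial. This proves the last assertion. Finally $b_2(S)=1$, and $K_S$ pulls back to $K_X+\frac13C$, which has square $1/3$ and positive degree on $\Phi$.
\end{proof}

\section{An auxiliary vector bundle and its sections}\label{s:bundle}

In this section we prove Proposition~\ref{p:exist}. The generic fiber of $X$ will be the sum of two torsors, given by a binary quartic and a ternary cubic.

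We say that a binary quartic or a ternary cubic has {\em type $(A,B)$} if it has the same $SL_2$- or $SL_3$-invariants as, respectively,
\begin{equation}\label{e:normal}
z(x^3+Axz^2+Bz^3),\qquad x^3+Axz^2+Bz^3+3w^2z.
\end{equation}
The associated curve of genus one then has Jacobian $y^2=x^3+Ax+B$; see e.g.~\cite{Fi08}. Given a critical point of the form, normalized so that one coordinate equals $1$, its {\em Hessian value} is the Hessian determinant in the remaining coordinates, divided by $6$ for a quartic and by $36$ for a cubic. At a critical point $\mathbf v$ the adjugate of the full Hessian matrix is a multiple of $\mathbf v\mathbf v^t$, and this determinant is the factor. Hence the Hessian value is unchanged by substitutions of determinant $\pm1$, for points with coordinates in any algebra.

Let $P,Q,R$ be points of $y^2=x^3+Ax+B$, and let
\[
T_R(Q)=2y_Ry_Q-(3x_R^2+A)x_Q+x_R^3-Ax_R-2B
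\]
be the equation of the tangent line at $R$. The addition formula gives
\begin{equation}\label{e:psi}
(x_P-x_{Q-R})\,T_R(Q)=\Psi_0+\Psi_2x_R+\Psi_3y_R+\Psi_4x_R^2+\Psi_5x_Ry_R+\Psi_6x_R^3,
\end{equation}
where
\begin{gather*}
\Psi_0=A^2-2Bx_P-4Bx_Q-Ax_Px_Q,\qquad\Psi_2=-Ax_P-3Ax_Q-6B,\\
\Psi_3=2x_Py_Q,\qquad\Psi_4=-3x_Px_Q-A,\qquad\Psi_5=-2y_Q,\qquad\Psi_6=x_P-x_Q.
\end{gather*}
We regard the $\Psi_i$ as bilinear forms in $(x_P,1)$ and $(x_Q,y_Q,1)$, that is, in the variables of the two forms~\eqref{e:normal}, with $y=\sqrt{-3}\,w$. For general $R$, the zero divisor of the bilinear form~\eqref{e:psi} is
\begin{equation}\label{e:divisor}
\{Q+P=R\}+\{Q-P=R\}+\{Q+2R=0\}.
\end{equation}

\begin{lemma}\label{l:normal}
Consider a quartic and a cubic over $\cO=\C[[\varepsilon]]$ of the same type $(A,B)$, with $4A^3+27B^2\neq0$. Suppose that, modulo $\varepsilon$, the quartic has a simple root and the cubic is irreducible. Then substitutions of determinant one over $\cO$ take them to the forms~\eqref{e:normal}. In these coordinates $(x:1)$ and $(x:0:1)$ are critical points over
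\[
\cZ=\cO[x]/(3x^2+A,\ 2Ax+3B),
\]
both with Hessian value $x$. Evaluation at this pair of points maps the $\cO$-module of bilinear forms onto $\cZ$, and the six forms $\Psi_i$ are a basis of the kernel.
\end{lemma}

\begin{proof}
An irreducible cubic has a smooth flex, where it meets its Hessian curve transversely. By Hensel's lemma the flex and the simple root lift to $\cO$. Moving them to infinity, completing the square and the cube, and rescaling by units, we obtain~\eqref{e:normal}. The assertions on critical points and surjectivity are immediate. The quotient of the module of bilinear forms by $\Psi_3,\ldots,\Psi_6$ is $\cO[x]/(3x^2+A)$, and there $\Psi_2=-2(2Ax+3B)$ and $\Psi_0=x\Psi_2$. So the $\Psi_i$ generate the kernel, which has rank six.
\end{proof}

We now introduce parameters $g,k,m$ and a variable $t$, and set
\begin{gather*}
n=\tfrac32m,\qquad a=g^4-3gm,\qquad h=\tfrac34(k^2-a),\\
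t_1=8k^3-6ak,\qquad t_2=n^2-10g^3n-2g^6,\qquad s=t-t_1,\qquad r=t-t_2.
\end{gather*}
Our two forms are
\begin{align*}
q(u,e)&=s^{-1}(e+hu)^4+3k(e+hu)^2u^2+seu^3,\\
F(U,V,W)&=r^{-1}V^3+W^3+6gUVW+3rU^2(W+mU).
\end{align*}
Putting $e+hu=s^{1/2}j$, $V=r^{2/3}v$ and $W=r^{1/3}w$ we get the forms
\begin{equation}\label{e:good}
\begin{aligned}
q/s&=j^4+3kj^2u^2+s^{1/2}ju^3-hu^4,\\
F/r&=v^3+w^3+6gUvw+3r^{1/3}U^2w+2nU^3,
\end{aligned}
\end{equation}
which have the same types as $q$ and $F$. The classical formulas for the invariants give the types $(4h-3k^2,\ s+8hk+2k^3)$ and $(6gn-3g^4,\ r+n^2-10g^3n-2g^6)$. Both are equal to $(-3a,t)$.

We need the critical points of $q$ and $F$. Let $\mathcal R=\Z[\frac16][g,k,m]$ and
\[
\cZ_0=\mathcal R[\xi]/(\xi^2-a),\qquad\text{where we put } t=2a\xi.
\]
Consider the pair of points over $\cZ_0$ given by $u=U=1$ and
\begin{equation}\label{e:node}
e=-k\xi+2k^2-a-h,\quad V=(n-2g^3)\xi-2g^5-5g^2n,\quad W=-g\xi-g^3-n.
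\end{equation}
They satisfy
\begin{gather*}
e+h=-(\xi-k)(\xi+2k),\qquad s=2(\xi-k)(\xi+2k)^2,\\
V^2=-2grW,\qquad VW=r(\xi+g^2),\qquad W^2+2gV+r=0.
\end{gather*}
It follows that, where $rs\neq0$, they are critical points of $q$ and $F$ with Hessian value $\xi$.

At $t=\infty$ we put $\tau=1/r$, $\la=s/r=1-(t_1-t_2)\tau$ and
\[
W_1=W+mU,\qquad W_2=rW_1-2gmV-\tfrac13m^3U,
\]
and we use the homogeneous coordinates
\begin{equation}\label{e:infty}
(\tau u:e)=(\al:1),\qquad(\tau^2U:\tau^2V:\tau W_2)=(\om:\be:1).
\end{equation}
Then $\tau W_1=\eta$, where $\eta=\tau+2gm\be+\frac13m^3\om$, and $\tau^4q$ and $\tau^5F$ become
\begin{align*}
q_\infty&=\la\al^3+3k\al^2(\tau+h\al)^2+\la^{-1}\tau(\tau+h\al)^4,\\
F_\infty&=\be^3+3\om^2+6g\om\be\eta+3m^2\om^2\eta-3m\tau\om\eta^2+\tau^2\eta^3.
\end{align*}
Both have type $(-3a\tau^4,\tau^6t)$. Modulo $\tau$ the quartic has a simple root and a triple root $\al=0$, and the cubic is irreducible with a cusp at $\be=\om=0$. Writing $\zeta$ for $x$, the relations defining $\cZ$ in Lemma~\ref{l:normal} are $\zeta^2=a\tau^4$ and $\tau^5(1+t_2\tau)=2a\zeta\tau^4$. They imply $\tau^6=0$, so we define
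\[
\cZ_\infty=\mathcal R[\tau,\zeta]/(\zeta^2-a\tau^4,\ \tau^5-2a\zeta\tau^4,\ \tau^6).
\]
This algebra is free over $\mathcal R$ with basis $\tau^i,\zeta\tau^i$, $0\le i\le4$, and $\zeta\tau^5=0$ in it. The critical points of Lemma~\ref{l:normal} satisfy
\begin{equation}\label{e:implicit}
q_\infty''(\al)=6\zeta,\qquad\partial_\om F_\infty=0,\qquad
\partial_\be^2F_\infty\,\partial_\om^2F_\infty-(\partial_\be\partial_\om F_\infty)^2=36\zeta.
\end{equation}
The Jacobian of this system at the origin is invertible in $\mathcal R$. Hence~\eqref{e:implicit} has a unique solution $(\al,\be,\om)$ in the nilpotent ideal $(\tau,\zeta)\subset\cZ_\infty$, and this solution commutes with specialization of the parameters.

\begin{defn}\label{d:matrix}
Consider the thirteen bilinear forms
\begin{equation}\label{e:forms}
e\cdot(r^2W_2,\,rW_2,\,W_2,\,W_1,\,rV,\,V,\,rU,\,U),\qquad u\cdot(rW_2,\,W_2,\,W_1,\,V,\,U).
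\end{equation}
To each of them associate a vector of $\cZ_\infty\oplus\cZ_0$ as follows. The second component is its value at~\eqref{e:node}. The first is the value of $\tau^3$ times the form at the solution of~\eqref{e:implicit}, namely
\[
(1,\,\tau,\,\tau^2,\,\tau^2\eta,\,\be,\,\tau\be,\,\om,\,\tau\om),\qquad\al\cdot(1,\,\tau,\,\tau\eta,\,\be,\,\om).
\]
A triple $(g,k,m)$ over a field is {\em special} if these thirteen vectors do not span the $12$-dimensional space $\cZ_\infty\oplus\cZ_0$. It is {\em admissible} if
$a(t_1-t_2)(t_1^2-4a^3)(t_2^2-4a^3)\neq0$.
\end{defn}

\begin{lemma}\label{l:special}
There is an admissible special triple in $\C^3$.
\end{lemma}

\begin{proof}
Take $(g,k,m)=(1,4,3)$ over $\F_7$. Then $a=-1$, $n=1$, $h=4$, $t_1=4$ and $t_2=3$, so the triple is admissible. In $\cZ_0$ we have
\[
r=4+5\xi,\qquad e=1+3\xi,\qquad V=6\xi,\qquad W_1=1+6\xi,\qquad W_2=0.
\]
In $\cZ_\infty$ we have $\zeta^2=-\tau^4$ and $\tau^5=5\zeta\tau^4$, and substitution shows that the solution of~\eqref{e:implicit} is
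\begin{align*}
\al&=3\tau^2+5\tau^3+\zeta(1+3\tau+4\tau^2+4\tau^3+5\tau^4),\\
\be&=\tau^2+4\tau^4+\zeta(1+6\tau+5\tau^2+3\tau^3+5\tau^4),\\
\om&=4\tau^3+2\tau^4+\zeta(6\tau+2\tau^2),
\end{align*}
with $\eta=\tau+6\tau^2+\tau^3+\zeta(6+6\tau+6\tau^2+4\tau^3+2\tau^4)$. The thirteen vectors are the rows of the following table.
\[
\begin{array}{l|c|c|c}
&1,\ldots,\tau^4&\zeta,\ldots,\zeta\tau^4&1,\xi\\\hline
er^2W_2&1\;0\;0\;0\;0&0\;0\;0\;0\;0&0\;0\\
erW_2&0\;1\;0\;0\;0&0\;0\;0\;0\;0&0\;0\\
eW_2&0\;0\;1\;0\;0&0\;0\;0\;0\;0&0\;0\\
eW_1&0\;0\;0\;1\;6&0\;0\;6\;6\;4&4\;2\\
erV&0\;0\;1\;0\;4&1\;6\;5\;3\;5&3\;4\\
eV&0\;0\;0\;1\;0&0\;1\;6\;5\;2&3\;6\\
erU&0\;0\;0\;4\;2&0\;6\;2\;0\;0&3\;3\\
eU&0\;0\;0\;0\;4&0\;0\;6\;2\;3&1\;3\\
urW_2&0\;0\;3\;5\;0&1\;3\;4\;4\;5&0\;0\\
uW_2&0\;0\;0\;3\;5&0\;1\;3\;4\;4&0\;0\\
uW_1&0\;0\;0\;0\;3&0\;0\;1\;6\;2&1\;6\\
uV&0\;0\;0\;0\;2&0\;0\;4\;5\;5&0\;6\\
uU&0\;0\;0\;0\;0&0\;0\;0\;1\;3&1\;0
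\end{array}
\]
Every row is orthogonal modulo $7$ to $(0,0,0,1,1\mid3,3,4,6,4\mid3,5)$, so the triple is special.

To lift it, set $g=1$ and let $I\subset\Z[\frac16][k,m]$ be the ideal of maximal minors of the $13\times12$ matrix. It is contained in $\mathfrak m=(7,k-4,m-3)$. Let $\mathfrak p\subset\mathfrak m$ be a minimal prime of $I$. Minimal primes of the ideal of maximal minors of an $(N+1)\times N$ matrix have height at most two~\cite{EN62}. If $7\in\mathfrak p$, there would be infinitely many special triples $(1,k,m)$ over $\overline\F_7$, contradicting Lemma~\ref{l:check} below. Hence $\Z[\frac16][k,m]/\mathfrak p$ has characteristic zero and embeds in $\C$. The resulting complex triple is special, and it is admissible because $\mathfrak p\subset\mathfrak m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:exist}]
Fix a triple as in Lemma~\ref{l:special}. Let $\K=\C(t)$ and let $E$ be the curve $y^2=x^3-3ax+t$ over $\K$. It has no rational point of order two, because the right-hand side is irreducible. Its $j$-invariant is non-constant, and its singular fibers are of type $I_1$ at the two roots of $t^2=4a^3$ and of type $II^*$ at infinity.

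The curves $X_2=\{y^2=q\}$ and $X_3=\{F=0\}$ are torsors under $E$. Let $X_\K$ be their sum, which comes with an addition map $X_2\times X_3\to X_\K$, and let $\pi\co X\to\CP^1$ be its relatively minimal model. Over any extension of $\K$, coordinates in which $q$ and $F$ are proportional to the forms~\eqref{e:normal} single out a ramification point $o_2\in X_2$ and a flex $o_3\in X_3$. Using $o_2$, $o_3$ and $o_2+o_3$ as origins we identify the three torsors with $E$. Up to the sign of $y$, the first two identifications are those given by the coordinates. A different choice translates $(P,Q,R)\in X_2\times X_3\times X_\K$ by $(\epsilon_2,\epsilon_3,\epsilon_2+\epsilon_3)$, where $2\epsilon_2=3\epsilon_3=0$, and this preserves~\eqref{e:divisor}. Therefore~\eqref{e:psi} defines a morphism
\[
\psi\co X_\K\to\mathbb P(\cW_\K)
\]
over $\K$, where $\cW_\K$ is the six-dimensional space of bilinear forms in $(u,e)$ and $(U,V,W)$. Since the $\Psi_i$ are independent, $\psi$ is given by a complete linear system of degree six.

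Let $\cW$ be the vector bundle on $\CP^1$ with generic fiber $\cW_\K$ whose sections over $\C$ are the forms with polynomial coefficients, and whose stalk at infinity is spanned by $\tau^{-3}$ times the products of the coordinates~\eqref{e:infty}. Its degree is $18-3-8=7$, so $\chi(\cW)=13$. The forms~\eqref{e:forms} are linearly independent global sections. At the roots of $t^2=4a^3$ the discriminant vanishes simply, so each of $q$ and $F$ has a single node, given by~\eqref{e:node}, and Lemma~\ref{l:normal} applies. By that lemma, evaluation is a surjection of sheaves $\cW\to\cZ_\infty\oplus\cZ_0$. Its kernel $\cK$ has $\chi(\cK)=1$, while $h^0(\cK)\ge2$ because the triple is special. By Serre duality the bundle $\cV=\cK^\vee(-2\cdot\infty)$ satisfies
\begin{equation}\label{e:chi}
\chi(\cV)=-1,\qquad H^0(\cV)\neq0.
\end{equation}

We now identify $\cV$ with the direct image of a line bundle on $X$. For $b\in\CP^1$ put $\nu_b=2$ if $b=t_1$, $\nu_b=3$ if $b=t_2$ and $\nu_b=1$ otherwise. Let $\cO_b'$ be the extension of degree $\nu_b$ of the completed local ring at $b$, with normalized valuation $v_b$. Lemma~\ref{l:normal} applies over $\cO'_b$: we replace $q$ at $t_1$ and $F$ at $t_2$ by the forms~\eqref{e:good}, and we use $q_\infty,F_\infty$ at infinity. Let $\cK'_b$ be the $\cO'_b$-span of the resulting forms $\Psi_i$, multiplied by $\tau^{-3}$ if $b=\infty$. If $\nu_b=1$ this is the completed stalk of $\cK$. If $\nu_b>1$ then $\cZ=0$, so $\cK'_b$ is spanned by the products of the chosen coordinates.

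Over $\cO'_b$ the curve $X_\K$ acquires a Weierstrass model. Extend $v_b$ to its function field as the order of vanishing along the special fiber. The functions $1,x,y,x^2,xy,x^3$ are linearly independent on that fiber. Hence, for non-zero $M,M'\in\cW_\K^\vee$,
\begin{equation}\label{e:valuation}
v_b\Big(\frac{M'\circ\psi}{M\circ\psi}\Big)=\|M'\|_b-\|M\|_b,\qquad\text{where }\|M\|_b=\min_{\Psi\in\cK'_b}v_b(M(\Psi)).
\end{equation}
Moreover, $M'$ is a section of $\cV$ near $b$ if and only if $\|M'\|_b\ge d_b$, where $d_\infty=2$ and $d_b=1-\nu_b$ for $b\neq\infty$.

If $\nu_b=1$ the torsor is locally trivial, so $X$ has the same fiber as $E$ over $b$. Let $\overline X$ be obtained by contracting the curves $\Theta_i$ in the fiber at infinity. Over $\cO'_b$ it is then the Weierstrass model. If $\nu_b>1$ the Weierstrass model over $\cO'_b$ is smooth. The Galois group acts on its special fiber by translations, and the quotient is the minimal model of $X_\K$. By~\eqref{e:valuation} and the form of the coordinates in~\eqref{e:good}, $v_b$ takes the value $1$ on $\K(X_\K)$, while $v_b(t-b)=\nu_b$. So the fiber of $X$ over $b$ is a smooth curve with multiplicity $\nu_b$. Thus $X$ has the required singular fibers, and for every $b$ the valuation $v_b$ is the order along the reduced fiber $\Phi_b$ of $\overline X$, which is irreducible.

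Let $M$ be a non-zero global section of $\cV$. Let $\overline C\subset\overline X$ be the closure of the divisor $\{M\circ\psi=0\}\subset X_\K$, and put
\[
\overline L=\overline C+\sum_b(\|M\|_b-d_b)\,\Phi_b.
\]
This is an effective divisor, and by~\eqref{e:valuation} the direct image of $\cO(\overline L)$ is $\cV$. It is Cartier, because on the Weierstrass model at infinity it is linearly equivalent to six times the zero section. Let $L$ be its pull-back to $X$. Then $\pi_*\cO(L)=\cV$ and $R^1\pi_*\cO(L)$ has finite support, so $\chi(L)\le-1$ by~\eqref{e:chi}. Since $K_X\cdot L=1$ by~\eqref{e:canonical}, Riemann--Roch gives $L^2\le-3$.

Write $L=C+D$, with $C$ horizontal and $D$ vertical and effective. Since $C\cdot\Phi=6$ is the least possible positive degree, $C$ is reduced and irreducible. The divisor $L$ has degree zero on the $\Theta_i$ and positive degree on every other vertical curve. Hence
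\[
C^2=L^2-2L\cdot D+D^2\le-3.
\]
On the other hand $C^2=2p_a(C)-3$ by adjunction. Therefore $C$ is a smooth rational curve with $C^2=-3$, and $L\cdot D=D^2=0$. The first equality shows that $D$ is supported on the $\Theta_i$, and then the second shows that $D=0$. We conclude that $C\cdot\Theta_i=L\cdot\Theta_i=0$.
\end{proof}

\section{Square-integrable sections on infinite covers}\label{s:L2}

This section is independent of the previous ones. Let $G$ be an infinite discrete group acting faithfully, properly and cocompactly by biholomorphisms on a connected complex surface $Y$. All line bundles are Hermitian and $G$-equivariant, and we assume that one of them has positive curvature. Thus $Y$ has a complete invariant K\"ahler form $\Omega$. Fix a smooth, compactly supported function $\rho\ge0$ with $\sum_{\gamma\in G}\rho\circ\gamma=1$.

Let $\cH(L)$ be the Hilbert space of square-integrable holomorphic sections of $L$. By the mean value inequality such sections tend to zero at infinity. For a closed subspace $H$ with orthonormal basis $\{\sigma_i\}$, the Bergman function $B_H=\sum|\sigma_i|^2$ is continuous and bounded. By the $L^2$ estimates for $\bar\partial$~\cite[VIII.6]{De} there is a line bundle $L_0$ such that the sections in $\cH(L_0)$ have no common zero. By invariance,
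\begin{equation}\label{e:bergman}
\inf_YB_{\cH(L_0)}>0.
\end{equation}

Attach independent random variables $\theta_y$, uniform in $[0,1]$, to the points $y\in Y$ with trivial stabilizer. A {\em random subspace} is a closed subspace $H\subset\cH(L)$ which depends measurably and equivariantly on the variables of countably many orbits. A point with trivial stabilizer lying outside these orbits is called {\em fresh}. Since $G$ is infinite its Bernoulli shifts are ergodic, so invariant events have probability $0$ or $1$. We set
\[
\dim H=\E\int_Y\rho\,B_H .
\]
This vanishes if and only if $H=0$ almost surely. It is the von Neumann dimension associated with the trace $\Tr T=\E\tr(\rho^{1/2}T\rho^{1/2})$ on equivariant random operators. On an equivariant Hilbert sum $\bigoplus_{y\in Gx}J_y$ over a free orbit, the corresponding trace is $\E\tr T_{xx}$. As usual, polar decomposition gives $\dim H=\dim\ker j+\dim\overline{j(H)}$ for bounded equivariant maps $j$ (cf.~\cite[Chapters~1 and~9]{Lu02}).

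\begin{prop}\label{p:four}
If $Y$ contains at most countably many irreducible compact curves, then $\dim\cH(L^{\otimes2})\ge4\dim\cH(L)$ for every $L$.
\end{prop}

For $\Pi\subset Y$ let $H(d\Pi)\subset H$ consist of the sections vanishing to order at least $d$ at each point of $\Pi$. Put $r_d=d(d+1)/2$. For a fresh point $x$ and $\mu\in[0,1]$ let $\Pi_{x,\mu}=\{y\in Gx:\theta_y<\mu\}$.

\begin{lemma}\label{l:drop}
Let $H$ be a random subspace, $x$ a fresh point and $r$ the expected codimension of $H(d\{x\})$ in $H$. Then $\dim H-\dim H(d\Pi_{x,\mu})$ is at most $\mu r$, and it equals $\mu r+o(\mu)$ as $\mu\to0$.
\end{lemma}

\begin{proof}
Let $J_y$ be the space of $(d-1)$-jets of $L$ at $y$. The jet map $j\co H\to\bigoplus_{y\in Gx}J_y$ is bounded by Cauchy's estimates. Write $\Pi=\Pi_{x,\mu}$. The difference of dimensions is the dimension of the closure of $1_\Pi j(H)$. This space is contained in $\bigoplus_{y\in\Pi}j_y(H)$, which has dimension $\mu r$ because $\Pi$ is independent of $H$.

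For the lower bound let $T=jj^*$ and fix $\epsilon>0$. Let $R$ be the block diagonal operator whose $y$-block is $T_{yy}^{-1/2}$ on the eigenspaces of $T_{yy}$ with eigenvalue at least $\epsilon$, and zero on the others. Let $r(\epsilon)$ be the expected rank of this block, and put $T'=1_\Pi RTR1_\Pi$. The diagonal blocks of $RTR$ are projections, and an off-diagonal block survives in $T'$ with probability $\mu^2$. Since $RTR$ is uniformly bounded,
\[
\Tr T'=\mu\,r(\epsilon),\qquad\Tr T'^2=\mu\,r(\epsilon)+O(\mu^2).
\]
By the Cauchy--Schwarz inequality, the closure of the range of $T'$ has dimension at least $\mu\,r(\epsilon)-O(\mu^2)$. The same then holds for $1_\Pi j$. As $\epsilon\to0$ we have $r(\epsilon)\to r$.
\end{proof}

\begin{lemma}\label{l:zero}
Let $x$ be a point with trivial stabilizer lying on no compact curve, and let $c>0$. Then $\cH(L)(d\Pi_{x,c/d})=0$ almost surely for all large $d$.
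\end{lemma}

\begin{proof}
Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and rescale $\Omega$ so that it dominates the Chern forms of $L$ and $L_0$. Fix an integer $N$ with $cN>\int\rho\,\Omega^2$.

The subspace $\cH(L_0)(N\{x\})$ has finite codimension. On its common zero set $B_{\cH(L_0)}$ is therefore a finite sum of functions which tend to zero at infinity. By~\eqref{e:bergman} this analytic set is compact, so $x$ is an isolated point of it. Choose finitely many sections $\sigma_i$ of the subspace having $x$ as an isolated common zero. Put $f_0=\log\sum|\sigma_i|^2+c_0$, with $c_0$ so large that $f_0>0$ on the boundary of a small ball around $x$. Define $f=f_0$ on the ball and $f=\max(f_0,0)$ outside. Then $f$ has compact support, $\Omega+dd^cf\ge0$, and $f$ is continuous away from $x$. Near $x$ we have $f\le N\log|z|^2+O(1)$. Let $Q$ be a compact neighborhood of the support of $f$. For each closed positive $(1,1)$-current $T$, Stokes' theorem and the comparison theorem for Lelong numbers~\cite[III.4 and III.7]{De} give
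\begin{equation}\label{e:lelong}
\int_QT\wedge\Omega=\int_QT\wedge(\Omega+dd^cf)\ge N\,\nu(T,x).
\end{equation}

Put $\Pi=\Pi_{x,c/d}$ and suppose that $H=\cH(L)(d\Pi)$ is almost surely non-zero. Then $T=\Omega+dd^c\log B_H$ is an equivariant random closed positive current, with Lelong number at least $d$ at each point of $\Pi$. The function $\varphi_i=\E\max(\log B_H,-i)$ is bounded and $G$-invariant. Since $\sum\rho\circ\gamma=1$, it follows that $\int\rho\,dd^c\varphi_i\wedge\Omega=0$. Letting $i\to\infty$, Fatou's lemma yields
\[
\E\int\rho\,T\wedge\Omega\le\int\rho\,\Omega^2.
\]
Let $\Pi'$ consist of those $\gamma x\in\Pi$ for which $\gamma Q$ meets no other $\gamma'Q$ with $\gamma'x\in\Pi$. If $Q$ meets $l$ of its other translates, then $x\in\Pi'$ with probability $\frac cd(1-\frac cd)^l$. By equivariance and~\eqref{e:lelong},
\begin{align*}
\E\int\rho\,T\wedge\Omega&\ge\sum_{\gamma\in G}\E\Big(1_{\gamma x\in\Pi'}\int_{\gamma Q}\rho\,T\wedge\Omega\Big)\\
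&=\E\Big(1_{x\in\Pi'}\int_QT\wedge\Omega\Big)\ge cN\Big(1-\frac cd\Big)^l.
\end{align*}
For large $d$ this contradicts the choice of $N$.
\end{proof}

\begin{lemma}\label{l:jets}
Under the hypothesis of Proposition~\ref{p:four}, let $H$ be a non-zero random subspace and $d\ge1$. There is a fresh point $x$ such that $H(d\{x\})$ has codimension $r_d$ in $H$ almost surely.
\end{lemma}

\begin{proof}
Let $r'_d$ be the maximum over $y\in Y$ of the codimension of $H(d\{y\})$. It is attained off a proper analytic subset, and by ergodicity it is almost surely constant. By Fubini's theorem it is enough to prove that $r'_d=r_d$.

Suppose that $r'_{d_0}<r_{d_0}$. On some open set the $(d_0-1)$-jets of $H$ form a proper holomorphic subbundle of the jet bundle. So, on a smaller open set, $H$ is annihilated by a holomorphic linear differential operator of order $i<d_0$ with nowhere zero symbol. The derivatives of this equation of order less than $d-i$ are independent linear conditions on $(d-1)$-jets. Hence $r'_d\le r_d-r_{d-i}\le d_0d$ for $d\ge d_0$. Take a fresh point $x$ lying on no compact curve, and let $c=\dim H/(2d_0)$. By Lemma~\ref{l:drop} we have $\dim H(d\Pi_{x,c/d})\ge\frac12\dim H$ for all large $d$, contradicting Lemma~\ref{l:zero}.
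\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:four}]
Fix $d$. Consider the functions $\mu$ from the set of free orbits to $[0,1]$ whose values have a finite sum $|\mu|$, and put $\Pi_\mu=\{y:\theta_y<\mu(Gy)\}$. Let $\mathcal M$ be the set of those which satisfy
\begin{equation}\label{e:greedy}
\dim\cH(L^{\otimes2})(2d\,\Pi_\mu)\le\dim\cH(L^{\otimes2})-(r_{2d}-1)|\mu|.
\end{equation}
It contains $\mu=0$. Say that $\mu\preceq\mu'$ if $\mu'$ agrees with $\mu$ on the support of $\mu$. Along a chain in $\mathcal M$ the sum $|\mu|$ is bounded and strictly increasing. So the chain has a cofinal sequence, whose limit again satisfies~\eqref{e:greedy}. Let $\mu$ be a maximal element. The left-hand side of~\eqref{e:greedy} is then zero, since otherwise Lemmas~\ref{l:jets} and~\ref{l:drop} would allow us to add one more orbit to the support.

If $\sigma\in\cH(L)(d\Pi_\mu)$ then $\sigma$ is bounded, so $\sigma^2\in\cH(L^{\otimes2})(2d\,\Pi_\mu)$. Thus $\cH(L)(d\Pi_\mu)=0$ almost surely. Applying Lemma~\ref{l:drop} one orbit at a time, and passing to the limit by dominated convergence, we obtain $\dim\cH(L)\le r_d|\mu|$. Together with~\eqref{e:greedy} this gives
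\[
\dim\cH(L^{\otimes2})\ge\frac{r_{2d}-1}{r_d}\dim\cH(L),
\]
and the fraction tends to $4$ as $d\to\infty$.
\end{proof}

\section{The fundamental group of the smooth locus}\label{s:proof}

We return to the surface $S$ of Section~\ref{s:lattice} and suppose that $G=\pi_1(S^0)$ is non-trivial. By Lemma~\ref{l:lattice} the local fundamental group $\Z/3\Z$ of the cyclic singularity injects into $G$. The local group of the $E_8$ point is the binary icosahedral group, so the kernel of its map to $G$ has order $1$, $2$ or $120$. Complete the universal cover of $S^0$ to a normal surface over $S$. The points over the cyclic singularity are smooth, and those over the $E_8$ point are respectively smooth, of type $A_1$ or of type $E_8$. Let $Y$ be the minimal resolution.

The group $G$ acts faithfully, properly and cocompactly on $Y$, and $K_Y$ is the pull-back of $K_S$. The quotient $Y/G$ is a partial resolution of $S$, hence a projective orbifold, so $Y$ has a positive equivariant line bundle. Since $S^0$ has Euler number $1$, the orbifold Chern numbers of $Y/G$ are
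\[
c_1^2=\frac13,\qquad c_2=1+\frac13+\epsilon,\qquad\text{with }\epsilon=\frac1{120},\ \frac2{60},\ 9
\]
in the three cases. Accordingly,
\begin{equation}\label{e:chivalues}
\chi:=\frac{c_1^2+c_2}{12}=\frac{67}{480},\quad\frac{17}{120},\quad\frac89.
\end{equation}

\begin{lemma}\label{l:finite}
The group $G$ is finite.
\end{lemma}

\begin{proof}
Suppose that $G$ is infinite. We first check the hypothesis of Proposition~\ref{p:four}. If it failed, then, $H_2(Y;\Z)$ being countable, there would be two distinct homologous irreducible compact curves $\Gamma,\Gamma'$ which are not contracted in $S$. Then $\Gamma$ has non-negative intersection with every irreducible curve of $Y$. The image of $\Gamma$ in $S$ is ample because $b_2(S)=1$. Its pull-back has positive degree on $\Gamma$, and is a locally finite combination of translates of $\Gamma$ and exceptional curves. So $\Gamma\cdot\Delta>0$ for some irreducible compact curve $\Delta$. A non-zero holomorphic section of $L_0$ therefore vanishes along $\Delta$ to order at most $L_0\cdot\Gamma$. Hence $\cH(L_0)$ injects into the space of sections on a thickening of $\Delta$, which is finite-dimensional. Then $B_{\cH(L_0)}$ tends to zero at infinity, contradicting~\eqref{e:bergman}.

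Let $h^i(L)$ be the von Neumann dimension of the space of square-integrable harmonic $(0,i)$-forms with values in $L$. Atiyah's $L^2$-index theorem, in the version for proper cocompact actions~\cite{Wa14}, states that $\sum(-1)^ih^i(L)=\int_Y\rho\,\mathrm{Td}(Y)\,\mathrm{ch}(L)$. The integral equals $\chi$ for $L=K_Y$ and $\chi+\frac13$ for $L=K_Y^{\otimes2}$.

We have $h^2(K_Y)=0$, because $Y$ is complete of infinite volume. A very ample multiple of $K_S$ induces an invariant metric on $K_Y$ whose curvature is semipositive, and positive on a dense open set. By the Bochner--Kodaira--Nakano inequality~\cite[VIII.4]{De}, a square-integrable harmonic $(2,1)$-form with values in $K_Y$ vanishes on that set. Thus $h^1(K_Y^{\otimes2})=0$. Proposition~\ref{p:four} now gives
\[
\chi+\frac13\ge h^0(K_Y^{\otimes2})\ge4h^0(K_Y)\ge4\chi.
\]
So $\chi\le1/9$, which contradicts~\eqref{e:chivalues}.
\end{proof}

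\begin{proof}[Proof of Theorem~\ref{t:main}]
The first three properties follow from Proposition~\ref{p:exist}, Equation~\eqref{e:canonical} and Lemma~\ref{l:lattice}. Suppose that $G\neq1$. By Lemma~\ref{l:finite}, $Y$ is a minimal projective surface of general type with $K_Y^2=|G|/3$ and $\chi(\cO_Y)=|G|\chi$. Since the latter is an integer, in the three cases of~\eqref{e:chivalues} the order $|G|$ is at least $480$, $120$ and $9$. Hence $3\chi(\cO_Y)-K_Y^2$ is at least $41$, $11$ and $21$, and in every case
\[
K_Y^2<3\chi(\cO_Y)-10\le3p_g(Y)-7.
\]
By~\cite[Th\'eor\`eme~5.5]{Be79}, the canonical map of a minimal surface of general type with $K^2<3p_g-7$ has degree two onto a ruled surface. The corresponding involution $\iota$ of $Y$ commutes with $G$. It does not belong to $G$, because a ruled surface cannot dominate $X$. So $\iota$ induces a non-trivial birational involution of $X$, which is biregular since $X$ is minimal.

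This involution preserves the elliptic fibration, the double fiber, the triple fiber and the fiber of type $II^*$. Therefore it acts trivially on the base, and restricts to an involution of the generic fiber. It is not a translation, because the Jacobian has no rational point of order two. Hence its fixed points form a divisor of degree $4$ on the generic fiber. This is impossible, since all such degrees are multiples of $6$.
\end{proof}

It remains to prove the finiteness statement used in Lemma~\ref{l:special}. Its proof depends only on Definition~\ref{d:matrix}.

\begin{lemma}\label{l:check}
There are only finitely many special triples $(1,k,m)$ over $\overline\F_7$.
\end{lemma}

\begin{proof}
Give $g,k,m,\xi,\tau,\zeta$ the weights $1,2,3,2,-6,-10$. The two components of each of the thirteen vectors are homogeneous, and their weights differ by $25$. So the special triples form a weighted cone. It is enough to show that this cone meets the plane $g=0$ at most in the origin, for then it has dimension at most one.

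Let $g=0$ and put $\kappa=k^3$. Then $\xi^2=\zeta^2=\tau^5=0$, and in $\cZ_0$ we have
\[
r=3m^2,\qquad e=3k^2-k\xi,\qquad V=5m\xi,\qquad W_1=3m,\qquad W_2=4m^3.
\]
The solution of~\eqref{e:implicit} is
\begin{align*}
\om={}&4m\tau^3+4m^3\tau^4,\qquad\be=\zeta(1+6m^2\tau+4m^4\tau^2+6m^6\tau^3+2m^8\tau^4),\\
\al={}&-k\big(\tau^2+(3m^2+2\kappa)\tau^3+(2m^4+5m^2\kappa+5\kappa^2)\tau^4\big)\\
&+\zeta\big(1+3m^2\tau+(2m^4+2\kappa^2)\tau^2+(6m^6+4m^2\kappa^2+4\kappa^3)\tau^3\\
&\qquad\quad+(4m^8+3m^4\kappa^2+6m^2\kappa^3+3\kappa^4)\tau^4\big),
\end{align*}
and $\tau\eta=\tau^2+6m^4\tau^4$. Let $\phi_\infty$ and $\phi_0$ be linear functionals on $\cZ_\infty$ and $\cZ_0$ which take equal values on the two components of each of the thirteen vectors. We must show that both vanish. Put $x_i=\phi_\infty(\tau^i)$, $y_i=\phi_\infty(\zeta\tau^i)$, $c_0=\phi_0(1)$ and $c_1=\phi_0(\xi)$. By homogeneity we may assume that $m=1$ or $(k,m)=(1,0)$.

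Suppose that $m=1$. The forms $eU$, $eW_1$ and $erU$ give
\[
4x_4=\phi_0(e),\qquad x_3=3\phi_0(e),\qquad4x_3+4x_4=3\phi_0(e).
\]
Hence $\phi_0(e)=0$, that is $kc_1=3k^2c_0$, and using the forms $er^iW_2$ we see that all the $x_i$ vanish. The forms $uU$, $uW_1$ and $eV$ give
\[
c_0=4y_3+2y_4,\quad y_2=2y_3+(5+5\kappa^2)y_4,\quad y_1=(5+5\kappa)y_3+(6+6\kappa+5\kappa^2)y_4,
\]
and $erV$ expresses $y_0$ in terms of $y_3$ and $y_4$. Then $uV$ (when $k\neq0$), $eV-uW_2$ and $erV-urW_2$ give the three equations
\[
\begin{pmatrix}
1+2\kappa&3+3\kappa+3\kappa^2\\
3+2\kappa+5\kappa^2&2+\kappa+4\kappa^2+3\kappa^3\\
4+6\kappa^2+3\kappa^3&1+5\kappa^2+\kappa^3+\kappa^4
\end{pmatrix}
\begin{pmatrix}y_3\\y_4\end{pmatrix}=0.
\]
The two minors involving the first row are $5\kappa f$, where $f=\kappa^3+5\kappa^2+5\kappa+5$, and
\[
3+4\kappa+3\kappa^2+5\kappa^3+4\kappa^4=(4\kappa-1)f+(1+\kappa)(1+2\kappa).
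\]
They have no common root, because $f(-1)=4$ and $f(3)=1$. So both functionals vanish if $k\neq0$. If $k=0$, the last two rows are independent and $uV$ gives $c_1=0$, with the same conclusion.

Finally, suppose that $(k,m)=(1,0)$. The forms divisible by $e$, together with $uU$, show that $x_0,\ldots,x_3,y_0,y_1,c_0,c_1$ vanish. The forms $uW_1$, $uW_2$, $urW_2$ and $uV$ give
\[
y_2+2y_4=x_4,\quad2y_3+4y_4=2x_4,\quad2y_2+4y_3+3y_4=5x_4,\quad y_2+2y_3+5y_4=0.
\]
The last two equations imply $x_4=0$. The first two then give $y_2=y_3=-2y_4$, and the fourth gives $y_4=0$.
\end{proof}

\end{document}
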